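\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\CC{\mathbb C}\def\FF{\mathbb F}\def\QQ{\mathbb Q}
\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\GG{\mathbb G}
\def\Oc{\mathcal O}\def\Lc{\mathcal L}\def\Wc{\mathcal W}
\def\Ac{\mathcal A}\def\Bc{\mathcal B}\def\Sc{\mathcal S}
\def\lf{\mathfrak l}\def\gf{\mathfrak g}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hess}{Hess}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\sgn}{sgn}
\def\bb#1{\mathbf{#1}}

\begin{document}
\title{A Lefschetz theorem for quasimaps from a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents
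\addtocounter{section}{-1}

\section{Introduction}

Fix a smooth, projective, geometrically connected curve $X$ of genus $g$
over $\FF_q$. Kapranov, Schiffmann and Vasserot \cite{KSV} described the
Hall algebra of $X$ by means of constant terms of Eisenstein series. A
major application of this calculus has been enumerative: it led Schiffmann
\cite{Sch} to the Betti numbers of the moduli spaces of Higgs bundles for
$GL_n$, see also \cite{Mel}. For a general reductive group $G$ the link
between Higgs bundles and counting problems persists \cite{JY}, but the
formulas do not.

One can say where the difficulty lies. The fixed points of the scaling
action on Higgs bundles come from gradings $\gf=\bigoplus\gf_i$. They are
pairs $(E,\theta)$, where $E$ is a bundle for the group $L$ with Lie
algebra $\gf_0$ and $\theta$ is a section of the vector bundle associated
to $V=\gf_1$. (The twist by the canonical bundle can be absorbed into $E$.)
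For $GL_n$ the stabilizers of $L$ on $V$ are connected, and the counts
reduce to the zeta function of $X$. The opposite extreme is the grading of
a \emph{distinguished} nilpotent orbit, for which the generic stabilizer
is a finite group $\Gamma$. The pairs of degree $d$ with $\theta$
generically in the open orbit, called \emph{quasimaps}, then form a smooth
compactification $Q_d$ of a space of branched $\Gamma$-covers of $X$. The
groups $G_2$, $F_4$, $E_8$ produce in this way the covers of degree $3$,
$4$, $5$. The generating series of the numbers $|Q_d(\FF_q)|$ is a
Shintani zeta function \cite{SS}. Its poles and functional equation
control $Q_d$ in large degree, but leave undetermined a range of degrees
whose length is proportional to $g$.

The aim of this paper is a Lefschetz theorem for $Q_d$, valid for every
distinguished orbit of every semisimple group, in every genus and every
degree. It says that \emph{the Frobenius eigenvalues on $H^i(Q_d)$, for
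$i\ne\dim Q_d$, are given by constant terms attached to the proper Levi
subgroups of $G$}; see Theorem \ref{thm:main} and Corollary
\ref{cor:lef}. The middle Betti number then follows from a closed formula
for the Euler characteristic. There are two further consequences. After
twisting by a character of the Jacobian that satisfies an explicit
condition, the cohomology is concentrated in the middle degree, and its
dimension is known. Moreover, the Shintani zeta function satisfies
$$
|Z|\leqslant A^{g+1}\quad\text{on the critical line},
$$
with $A$ depending only on $G$. In terms of the discriminant $q^{2g-2}$
this is a Lindel\"of bound with exponent $O(1/\log q)$. The characteristic
is assumed large with respect to $G$ throughout.

For $L=\GG_m$ and $V=\mathbb A^1$ the Lefschetz theorem is Macdonald's
comparison of $\Sym^nX$ with the Jacobian \cite{Mac}. Quasimap spaces were
introduced in \cite{CKM}, and those of covers of low degree by Deopurkar
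\cite{Deo} and Chang \cite{Ch}. The last paper is the closest to this one.
It proves smoothness and properness in degrees $3$, $4$, $5$. In degrees
$3$ and $4$ it bounds the fibers of the branch map by Igusa zeta
functions, and computes the cohomology over the affine line by a
contracting $\GG_m$-action. Over $\QQ$, subconvexity in the $t$-aspect for
the cubic Shintani zeta function is due to Hough and Lee \cite{HL}.

Our results fall short of a formula for the Betti numbers of $G$-Higgs
moduli. Such a formula would also require the non-distinguished orbits
with disconnected stabilizer. These occur in our constant terms as well,
and we do not evaluate their contributions.

The proof rests on the observation that the divergent integral of the
theta series of $V$ converges $p$-adically. We write this integral as a
finite sum of products of a local and a global factor. If $r$ is the rank
of $G$, the weights of the global factor are $\geqslant-r$ and those of
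the local factor are $\geqslant r$, so the two bounds compensate exactly.
Several ingredients are borrowed. Theta integrals were regularized along a
fan by Sakellaridis \cite{Sak}. The right side of \eqref{eq:monopole} is
the monopole formula of \cite{CHZ}, and the positivity in Proposition
\ref{prop:delta} is the condition called ``good'' in \cite{GW}. Lemma
\ref{lem:bernstein} is a form of Bernstein's rationality argument. The
idea of determining a series by duality together with a bound on weights
appears in \cite{DP}.

Here is the plan. Section 1 proves two facts on graded Lie algebras, an
inequality between roots and a bound on weights. Section 2 studies local
zeta functions and the geometry of quasimaps. In Section 3 we define the
constant terms, state the main theorem in \S3.3 and discuss covers of low
degree in \S3.4. Section 4 constructs the $p$-adic integral and proves the
theorem.

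\section{Generalities on distinguished gradings.}

\subsection{Graded pairs.}
Let $G$ be a split reductive group, $T$ a split maximal torus of dimension
$r$, and $\Lambda$ its cocharacter lattice. An element $\xi\in\Lambda_\QQ$
which is integral on the roots defines a grading of $\gf$. Let $R_i$ be
the set of roots of degree $i$, let $L\supset T$ be the connected subgroup
with roots $R_0$, and put $V=\gf_1$. We call $(L,V)$ a \emph{graded pair}.
Symbols such as $V^{\lambda<0}$ denote sums of weight spaces of $\lambda$.

We use the following standard facts. They hold in characteristic zero, and
over any field of large characteristic \cite{Vin,McN}. The group $L$ has
finitely many geometric orbits on $V$, with smooth stabilizers. Every
rational point $u\in V$ is fixed by a rational cocharacter $\lambda$ of
$L$ such that
\begin{equation}\label{eq:JM}
V=[\lf,u]+V^{\lambda<0},\qquad \lf_u\subset\lf^{\lambda\geqslant0},
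\end{equation}
and the geometric conjugacy class of $\lambda$ depends only on the
geometric orbit of $u$. Indeed, one completes $u$ to a graded
$\mathfrak{sl}_2$-triple $(u,h,f)$ and takes a fixed positive multiple of
$h-2\xi$.

\subsection{Distinguished pairs.}
Except in \S1.4, we assume that $G$ is semisimple and $\dim V=\dim L$.
Equivalently, $2\xi$ is the neutral element of a distinguished nilpotent
\cite[Ch.~8]{CM}. Let $\Delta(u)$ be the determinant of
$[\,\cdot\,,u]:\lf\to V$ in Chevalley bases. It satisfies
$\Delta(hu)=\det(h)\Delta(u)$, where $\det$ is taken on $V$, and
$O=\{\Delta\neq0\}$ is the open orbit. Fix $e\in O$, with stabilizer
$\Gamma$ of order $N$. Let $\Pi=\pi_1(L)$ be the quotient of $\Lambda$ by
the coroots of $L$. The linear form
$$
n(\lambda)=\sum_{\alpha\in R_1}\alpha(\lambda)
$$
descends to $\Pi$.

\begin{lemma}\label{lem:positive}
If $0\neq\nu\in\Lambda_\RR$ and $V^{\nu\geqslant0}$ meets $O$, then
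$n(\nu)>0$.
\end{lemma}
\begin{proof}
Every monomial of $\Delta$ has $\nu$-weight $n(\nu)$. So if
$\Delta(u)\ne0$ with $u\in V^{\nu\geqslant0}$, then $n(\nu)\geqslant0$. In
case of equality the component of $u$ in $V^{\nu=0}$ also lies in $O$.
This is impossible, as that component is fixed by a nontrivial torus.
\end{proof}

For $y\in\frac1N\Lambda$ the roots that are integral on $y$ define a
graded pair $(\bar L_y,\bar V_y)$. If $\bar V_y\cap O$ is nonempty, it is
the open orbit of $\bar L_y$: the isomorphism $[\,\cdot\,,u]:\lf\to V$
restricts to the $\mu_N$-invariants. We then choose a point $e_y$ in it,
with stabilizer $\Gamma_y\subset\bar L_y$. Only finitely many pairs occur.

Call $\FF_q$ \emph{admissible} if its characteristic $p$ is large in terms
of $G$, and if $\mu_N$, the points $e_y$ and all points of the groups
$\Gamma_y$ are rational over it. In particular $p\nmid N$. Finite
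extensions of an admissible field are admissible.

\subsection{The function $\delta$.}
For $\lambda\in\Lambda_\RR$ put
$$
\delta(\lambda)=\sum_{\alpha\in R_1}|\alpha(\lambda)|
-\sum_{\alpha\in R_0}|\alpha(\lambda)|.
$$
The roots in $R_0\cup R_1$ cut $\Lambda_\RR$ into relatively open cones,
which we simply call \emph{cones}. They are pointed, since $\Gamma$ is
finite, and $\delta$ is linear on the closure of each. By a \emph{ray} of
a cone we mean the primitive vector of $\Lambda$ on an edge of its closure.

\begin{prop}\label{prop:delta}
We have $\delta(\lambda)>0$ for all $\lambda\neq0$.
\end{prop}
\begin{proof}
We may assume $G$ simple, and use the classification \cite[Ch.~8]{CM}. The
claim is clear for $\lambda$ central in $L$. This covers the principal
orbits, and hence type $A$.

\emph{Types $B$, $C$, $D$.} Let $\bigoplus M_i$ be the graded standard
representation. Here $i\in\ZZ$ in the orthogonal case and
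$i\in\frac12+\ZZ$ in the symplectic case; put $i_0=0$ or $\frac12$
accordingly. The Jordan blocks of $e$ have distinct sizes, so consecutive
dimensions $\dim M_i$ differ by at most $1$. Let $a_i(s)$ and $b_i(s)$ be
the numbers of eigenvalues of $\lambda$ on $M_i$ that are $\leqslant s$
and $>s$. Compute the weights of $\gf=\wedge^2M$ or $S^2M$, and write each
distance between two eigenvalues as the length of an interval. This gives
$$
\delta(\lambda)=-\frac12\int_\RR\sum_i(a_{i+1}-a_i)(b_{i+1}-b_i)\,ds
+\sum_{\beta}|\beta|,
$$
where $\beta$ runs over the eigenvalues on $M_{i_0}$. Two integers whose
sum lies in $\{-1,0,1\}$ have product $\leqslant0$. So
$\delta(\lambda)\geqslant0$. Suppose $\delta(\lambda)=0$, and let $s<0$.
Then $a_{\pm i_0}(s)=0$, and each $a_{i+1}-a_i$ equals either $0$ or
$\dim M_{i+1}-\dim M_i$. Hence $a_i(s)$ does not increase as $i$ moves
away from the middle, so it vanishes. Thus $\lambda$ has no negative
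eigenvalue on the self-dual space $M$, and $\lambda=0$.

\emph{Exceptional types.} The simple factors of $L$ are of type $SL_k$
with $k\leqslant5$; write $\bb k$ for the standard representation or its
dual. Let $s_j(\lambda)$ be the sum of $|\alpha(\lambda)|$ over the
positive roots of the $j$th factor. Say that a submodule $W\subset V$
\emph{supplies} a vector $(k_j)$ if
$$
\sum_{w\text{ weight of }W}|w(\lambda)|\geqslant\sum_jk_js_j(\lambda)
\quad\text{for all }\lambda.
$$
Supplied vectors form a convex set, and they add under direct sums. It
suffices to show that $V$ supplies a vector with all entries $>2$.

Given $\nu=\sum\nu_j\rho_j^\vee$, the left side is at least
$\sum_w\sgn(w(\nu))\,w(\lambda)$. The signs add up to zero, so the central
part of $\lambda$ drops out. Evaluating on dominant $\lambda$ gives a
supplied vector, which we label by $\nu_1\nu_2\cdots$. For instance, take
$W=\bb4\otimes\wedge^2\bb5$ and $\nu_1=\nu_2=1$. If $\lambda$ has
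decreasing eigenvalues $a_i$ and $b_i$, we obtain
$$
6(a_1-a_4)+2(a_2-a_3)+10(b_1-b_5)+4(b_2-b_4)\geqslant2s_1+\tfrac73s_2,
$$
which is the vector $(2,\frac73)_{11}$. In the same way $\bb k$ supplies
$1/(k-1)$; the module $\bb2\otimes\bb2$ supplies $(2,0)_{10}$ and
$(0,2)_{01}$; and $\bb2\otimes\bb3$ supplies $(3,0)_{10}$ and
$(1,1)_{11}$.

By a \emph{tail} on a factor $SL_k$ we mean one of the submodules
$$
\bb k,\qquad(\bb2\otimes\bb2')\oplus\bb2'\ \ (k=2),\qquad
\bb3\otimes\bb2'\ \ (k=3),
$$
where $\bb2'$ belongs to a further factor. By the vectors just listed, a
tail supplies any number below $1/(k-1)$ to $SL_k$, while supplying more
than $2$ to the further factor. The summands of $V$ correspond to the
nodes labelled $2$ in the weighted Dynkin diagram. By inspection, $V$ is a
sum of characters, tails and one \emph{core}. The table gives the core,
the vector that it must strictly exceed once the tails are counted, and a
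convex combination that does so.

\begin{center}\footnotesize
\renewcommand{\arraystretch}{1.25}\setlength{\tabcolsep}{4pt}
\begin{tabular}{llll}
orbits&core&to exceed&supplied\\\hline
$G_2(a_1)$&$S^3\bb2$&$2$&$4$\\
$F_4(a_1)$&$S^2\bb2$&$1$&$2$\\
$F_4(a_2)$&$\bb2\otimes S^2\bb2$&$(2,1)$&$.7(3,0)_{10}+.3(1,4)_{11}$\\
$F_4(a_3)$&$\bb2\otimes S^2\bb3$&$(2,2)$&$.2(6,0)_{10}+.8(2,3)_{11}$\\
$E_{6,7,8}(a_1),E_{7,8}(a_2)$&$\bb2$&$0$&$1$\\
$E_{6,7,8}(a_3),E_8(a_4)$&$\bb2\otimes\bb2\otimes\bb2$&$(1,1,2)$
 &$.8(2,2,2)_{111}+.2(0,0,4)_{001}$\\
$E_7(a_4),E_8(b_4),E_8(a_5)$&$\bb2\otimes\bb2\otimes\bb3$&$(1,2,\frac32)$
 &$.6(2,2,\frac32)_{111}+.35(0,2,2)_{011}+.05(0,6,0)_{010}$\\
$E_7(a_5),E_8(b_5),E_8(a_6)$&$\bb2\otimes\bb3\otimes\bb3$&$(2,2,\frac32)$
 &$.8(3,2,2)_{111}+.2(0,3,0)_{010}$\\
$E_8(b_6)$&$\bb2\otimes\bb3\otimes\bb4$&$(2,2,\frac53)$
 &$.7(3,2,\frac53)_{111}+.28(0,2,2)_{011}+.02(0,4,0)_{010}$\\
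$E_8(a_7)$&$\bb4\otimes\wedge^2\bb5$&$(2,2)$
 &$.9(2,\frac73)_{11}+.1(\frac{10}3,0)_{10}$
\end{tabular}
\end{center}
This exhausts the non-principal distinguished orbits.
\end{proof}

\subsection{Weights over the open orbit.}
Here $(L,V)$ is any graded pair of rank $r$, over a finite field of large
characteristic. We use the theory of weights \cite{Del}, and its extension
to stacks \cite{Sun}. Cohomology is always geometric.

\begin{prop}\label{prop:weights}
Let $Q$ be a proper Deligne--Mumford stack with a smooth morphism to
$[V/L]$, and let $\Lc$ be a local system on $Q$ with finite monodromy. For
$w$ in the open orbit put $U=Q\times_{[V/L]}\{w\}$. Then $H^i_c(U,\Lc)$
has weights $\geqslant i-r$.
\end{prop}
\begin{proof}
Let $a:L\to V$ be the smooth map $h\mapsto hw$, and put
$\mathcal K=a_!\overline\QQ_\ell$. It is enough to show that $\mathcal K$
has weights $\geqslant-r$. Indeed, this bound is preserved by smooth
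pullback and by $R\Gamma(Q,\Lc\otimes-)$, and the result of these
operations is $R\Gamma_c(U,\Lc)$. We check the bound on each costalk
$i_u^!\mathcal K$, by induction on $\dim V$. We may extend the field and
ignore shifts $[2k](k)$.

If $u$ is in the open orbit, the costalk is $R\Gamma_c$ of a torsor under
the stabilizer. The cohomology of a connected affine group of rank
$\leqslant r$ is an exterior algebra on at most $r$ generators, each of
weight one more than its degree. The bound follows by duality.

Otherwise take $\lambda$ as in \eqref{eq:JM}. Then $V^{\lambda<0}\ne0$,
and $S=u+V^{\lambda<0}$ is transversal to the orbit at $u$. As
$\mathcal K$ is equivariant, its costalk at $u$ is that of
$\mathcal K|_S$. Since $\lambda^{-1}$ contracts $S$ to $u$, the
contraction lemma \cite{Spr} identifies this costalk with
$R\Gamma_c(S,\mathcal K)=R\Gamma_c(a^{-1}S)$.

Let $P=L^\lambda\ltimes P^u$ be the parabolic subgroup with Lie algebra
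$\lf^{\lambda\leqslant0}$, and put
$Q'=P\backslash a^{-1}(V^{\lambda\leqslant0})$. This is a closed
subvariety of $P\backslash L$. The composition
$$
Q'\longrightarrow[V^{\lambda\leqslant0}/P]
\longrightarrow[V^{\lambda=0}/L^\lambda]
$$
is smooth, because $a$ is smooth. Its fiber over $u$ is
$P^u\backslash a^{-1}S$, which has the same $R\Gamma_c$ as $a^{-1}S$ up to
a shift $[2k](k)$. By \eqref{eq:JM}, the point $u$ lies in the open orbit
of the smaller graded pair $(L^\lambda,V^{\lambda=0})$, again of rank $r$.
The proposition for that pair gives the bound.
\end{proof}

\section{The quasimap spaces of a curve.}

From now on $\FF_q$ is admissible and $X$ has a rational point $x$. For
statements about Betti numbers, this restricts only the characteristic.
Let $K=\FF_q((\varpi))\supset\Oc$ be the completions at $x$. We identify
$\overline\QQ_\ell$ with $\CC$.

\subsection{Rings of point counts.}
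Let $\Wc$ be the group of complex numbers $\alpha$ with
$|\alpha|=q^{w/2}$ for an integer $w$, the weight. Then
$\Wc=\Wc_0\times t^\ZZ$, where $t=\sqrt q$ and $\Wc_0$ is the unit circle.
The group ring $\CC[\Wc]$ embeds into the ring of sequences by
$\alpha\mapsto(\alpha^m)_{m\geqslant1}$. Sums of Frobenius traces over the
$\FF_{q^m}$-points of a variety belong to it. For a stack of finite type
with affine stabilizers the same holds after inverting elements $1-t^a$,
as one sees by stratifying it into quotients by general linear groups.

Put $\Bc=\CC[\Wc_0\times\Pi]$, and write $z^d$ for the element $d\in\Pi$.
By a \emph{binomial} we mean $1-t^az^\nu$ with $a\neq0$ and $\nu\in\Pi$.
Let $\Ac$ be the localization of $\Bc[t^{\pm1}]$ at the binomials. An
element $f\in\Ac$ has two expansions, both compatible with products:
\begin{itemize}
\item $\widehat f\in\Bc((t))$ is the expansion in increasing powers of $t$;
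\item $f^+$ is the expansion in increasing values of $n(d)$, where
binomials with $n(\nu)=0$ are still inverted in increasing powers of $t$.
\end{itemize}
In both, the coefficient of $z^d$ lies in $\CC[\Wc_0]((t))$. Let $*$ be
the antilinear involution of $\Ac$ which fixes $t$ and inverts
$\Wc_0\times\Pi$. When we fix $m$ and let $z$ be a unitary character of
$\Pi$, it becomes complex conjugation.

\subsection{The open orbit over a local field.}
For $y\in\frac1N\Lambda$ consider the Moy--Prasad lattice
$V_y=V(K)\cap\varpi^yV(\Oc[\varpi^{1/N}])$. Reducing $\varpi^{-y}v$
defines a surjection $V_y\to\bar V_y(\FF_q)$, with kernel $V_{y+}$.
Likewise the parahoric subgroup $L_y$ maps onto $\bar L_y(\FF_q)$, with
kernel $L_{y+}$. Let $O_y\subset V_y$ be the set of vectors whose
reduction lies in $O$. Since the orbit map $L\to O$ is \'etale, Hensel's
lemma shows that
\begin{equation}\label{eq:hensel}
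L_{y+}\text{ acts simply transitively on }v+V_{y+},\qquad v\in O_y.
\end{equation}
For a pair $\gamma=(y,c)$ with $c\in\Gamma_y$, choose $v_\gamma\in O_y$
whose reduction is a twist of $e_y$ by $c$, in the sense of Lang's
theorem.

\begin{lemma}\label{lem:orbits}
There are finitely many pairs $\gamma$ and rational numbers $w_\gamma>0$,
unchanged by extension of $\FF_q$, such that
$$
\sum_{v\in L(K)\backslash O(K)}\frac{f(v)}{|L_v(K)|}
=\sum_\gamma w_\gamma f(v_\gamma)
$$
for every invariant function $f$. The $w_\gamma$ with $y=0$ add up to $1$.
\end{lemma}
\begin{proof}
Write $v\in O(K)$ as $he$, with $h$ defined over a Galois extension of $K$
whose ramification index divides $N$. In the extended building, the point
$h\cdot0$ depends only on $v$, since $\Gamma$ fixes $0$. It is therefore
Galois invariant, and by tame descent \cite{Pr} it lies in the building
over $K$. It is $L(K)$-conjugate to a point $y$ of the standard apartment,
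necessarily in $\frac1N\Lambda$. The vectors with associated point $y$ are
exactly those of $O_y$.

Choose representatives of the finitely many classes of such $y$, among
them $0$, in the closure of one alcove. By \eqref{eq:hensel} and Lang's
theorem, the groupoid $[O_y/L_y]$ is that of $\Gamma_y$ acting on itself
by conjugation. So we may let $c$ run over $\Gamma_y$ and take
$w_\gamma^{-1}=|\Gamma_y|\,[\operatorname{Stab}(y):L_y]$. The index does
not depend on $q$, because $L$ is split, and it equals $1$ for $y=0$.
\end{proof}

The same proof shows that every orbit in $O(\overline\FF_q((\varpi)))$
contains some $v_{(y,1)}$.

\subsection{Local zeta functions.}
Give $L(\Oc)$ and $V(\Oc)$ volume $1$. Let $\kappa:L(K)\to\Pi$ be the
degree map, so that $\kappa(\varpi^\lambda)=\lambda$. For
$\Phi\in C_c^\infty(V(K))$ and $v\in O(K)$ put
$$
I(\Phi,v)=\int_{L(K)}\Phi(hv)\,|\Delta(hv)|^{1/2}z^{\kappa(h)}\,dh.
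$$
Each coefficient is an integral over a compact set, since $\kappa(h)$
determines $|\Delta(hv)|$. Let $\Phi_0$ be the characteristic function of
$V(\Oc)$, and put $I_\gamma=I(\Phi_0,v_\gamma)$. The coefficient of $z^d$
in $I_\gamma$ is $t^{-k}|S_d(v_\gamma)(\FF_q)|$, where
$$
S_d(v)=\{h\in L(\Oc)\backslash L(K):\ \kappa(h)=d,\ hv\in V(\Oc)\}
$$
is a generalized affine Springer fiber, and $k=n(d)+n(y)$ is the valuation
of $\Delta(hv)$.

\begin{prop}\label{prop:local}
(a) The series $I_\gamma$, taken over all the fields $\FF_{q^m}$, define
an element of $\Ac$.

(b) Let $W_\lambda(u)$ be the length generating polynomial of the
stabilizer of $\lambda$ in the Weyl group of $L$. Then
\begin{equation}\label{eq:monopole}
\sum_\gamma w_\gamma I_\gamma I_\gamma^*=\frac1{(1-t^{-2})^r}
\sum_{\lambda\in\Lambda\ \mathrm{dominant}}
\frac{t^{-\delta(\lambda)}z^\lambda}{W_\lambda(t^{-2})}.
\end{equation}

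(c) We have $\widehat I_\gamma\in t^r\Bc[[t]]$.

(d) If $k>0$, then $\dim S_d(v_\gamma)\leqslant(k-1)/2$.
\end{prop}
\begin{proof}
(a) We count points in the paving of Goresky, Kottwitz and MacPherson
\cite{GKM}. The double cosets $L(\Oc)\varpi^\lambda L_y$ are indexed by
the $\bar L_y$-dominant elements $\mu=\lambda+y$. Put
$$
\Hess_\mu=\{h\in P_\mu\backslash\bar L_y:\
h\bar v_\gamma\in\bar V_y^{\mu\geqslant0}\},\qquad
a_i(\mu)=\sum_{\alpha\in R_i}\#\{j\in\ZZ:\alpha(\mu)<j<0\},
$$
where $P_\mu$ is the parabolic subgroup on whose roots $\mu\geqslant0$.
The orbit of $L_y$ fibers over $P_\mu\backslash\bar L_y$, with fibers of
size $q^{a_0(\mu)}$. For $h$ in this orbit, the proportion of
$v\in v_\gamma+V_{y+}$ with $hv\in V(\Oc)$ is $q^{-a_1(\mu)}$ above
$\Hess_\mu$, and zero elsewhere. By \eqref{eq:hensel} we may average over
$v$, and we get
\begin{equation}\label{eq:paving}
I_\gamma=\sum_\mu|\Hess_\mu(\FF_q)|\;
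t^{2a_0(\mu)-2a_1(\mu)-n(\mu)}z^{\mu-y}.
\end{equation}
The variety $\Hess_\mu$ depends only on the cone containing $\mu$. It is
the twist by $c$ of a fixed variety, so its count lies in $\CC[\Wc]$.
Adding to $\mu$ a ray $\nu$ of this cone multiplies the summand by
$t^{-\delta(\nu)}z^\nu$. This proves (a).

(b) For a unitary character $z$, compute in two ways the integral
$$
\int_{L(K)}\int_{V(K)}\Phi_0(hv)\Phi_0(v)\,|\det h|^{1/2}z^{\kappa(h)}
\,dv\,dh.
$$
On $L(\Oc)\varpi^\lambda L(\Oc)$ the inner integral is
$t^{-\sum_{R_1}|\alpha(\lambda)|}z^\lambda$, and this double coset has
volume $t^{\sum_{R_0}|\alpha(\lambda)|}W_0(q^{-1})/W_\lambda(q^{-1})$. The
sum converges absolutely by Proposition \ref{prop:delta}. On the other
hand, on the orbit of $v_0\in O(K)$ the substitution $v=h'v_0$ gives
$$
dv=(1-q^{-1})^r\,W_0(q^{-1})\,\frac{|\Delta(h'v_0)|}{|L_{v_0}(K)|}\,dh'.
$$
In the variables $hh'$ and $h'$ the integral over this orbit splits, and
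it equals the same constant times $|I(\Phi_0,v_0)|^2/|L_{v_0}(K)|$. Now
apply Lemma \ref{lem:orbits}. The identity holds for all $m$ and all
unitary $z$, and hence in $\Ac$.

(c) Split the sum in \eqref{eq:monopole} into cones $C$. By Stanley's
reciprocity theorem \cite{St}, we have an equality of rational functions
$$
\sum_{\lambda\in C\cap\Lambda}t^{-\delta(\lambda)}z^\lambda
=(-1)^{\dim C}\sum_{\lambda\in\overline C\cap\Lambda}
t^{\delta(\lambda)}z^{-\lambda},
$$
and the right side lies in $\Bc[[t]]$. So does $1/W_\lambda(t^{-2})$.
Hence the expansion of \eqref{eq:monopole} is divisible by $t^{2r}$. Let
$t^j$ be the lowest power occurring in any $\widehat I_\gamma$, with
coefficients $b_\gamma\in\Bc$. The element
$\sum w_\gamma b_\gamma b_\gamma^*$ has positive constant term. Therefore
$2j\geqslant2r$.

(d) At $z=1$ the right side of \eqref{eq:monopole} tends to $1$ as
$m\to\infty$. On the left all terms are nonnegative, and those with $y=0$
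and $k=0$ already contribute $1$. So
$q^{-mk/2}|S_d(v_\gamma)(\FF_{q^m})|\to0$ for $k>0$. The Lang--Weil
estimate gives $\dim S_d(v_\gamma)<k/2$.
\end{proof}

\subsection{Quasimaps.}
Let $Q_d$ be the stack of pairs $(E,\theta)$, where $E$ is an $L$-bundle
on $X$ of degree $d\in\Pi$ and $\theta\in H^0(X,V_E)$ lies generically in
$O$. Note that $\deg V_E=n(d)$. For $y$ as in Lemma \ref{lem:orbits},
define $Q^y_d$ in the same way, with the parahoric group $L_y$ and the
lattice $V_y$ in place of $L(\Oc)$ and $V(\Oc)$ at $x$. Reduction at $x$
gives a morphism $\ev:Q_d^y\to[\bar V_y/\bar L_y]$.

We shall use Harder's reduction theory \cite{Har} in the following form.
Over an algebraically closed field, every bundle with reductive structure
group has a Borel reduction whose degree $\mu$ satisfies
\begin{equation}\label{eq:harder}
\alpha(\mu)\geqslant-2g\quad\text{for all simple roots }\alpha.
\end{equation}
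Bundles for which $\mu$ is bounded form a bounded family.

\begin{prop}\label{prop:proper}
The stack $Q^y_d$ is a smooth and proper Deligne--Mumford stack of
dimension $n(d)-n(y)$, and $\ev$ is smooth. For a given value of $n(d)$,
only finitely many $Q_d^y$ are nonempty.
\end{prop}
\begin{proof}
The argument follows \cite{CKM,Ch}. Deformations are governed by the
complex $\lf_E\to V_E$. Its differential is injective, with a torsion
cokernel $\mathcal T$ of length $n(d)-n(y)$. So there are neither
obstructions nor infinitesimal automorphisms, and the tangent space is
$H^0(\mathcal T)$. This space surjects onto the cokernel of
$\bar\lf_y\to\bar V_y$. Hence $\ev$ is smooth.

For properness take first $y=0$, and allow $\theta$ a pole of fixed order
at $x$. Suppose that, with $n(d)$ fixed, the degrees $\mu$ in
\eqref{eq:harder} were unbounded. A limit $\nu$ of the directions
$\mu/|\mu|$ is dominant and satisfies $n(\nu)=0$. Far along the sequence,
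the bundle associated to $V/V^{\nu\geqslant0}$ is an extension of very
negative line bundles. Then $\theta$ lies in $V^{\nu\geqslant0}$, contrary
to Lemma \ref{lem:positive}. So the stack is of finite type.

Next consider a pair over the fraction field of a discrete valuation ring
$R$. At the generic point of the curve it is a $\Gamma$-torsor. By
Abhyankar's lemma, after a finite extension of $R$ this torsor extends,
uniquely, to the generic point of the special fiber. The pair is then
defined outside finitely many closed points of the regular surface $X_R$.
The bundle extends uniquely across them by \cite[Thm.~6.13]{CTS}, and so
does $\theta$. This verifies the valuative criterion.

For general $y$, choose an Iwahori subgroup contained in $L_y\cap L(\Oc)$.
Adding a reduction to it gives a proper surjective cover of $Q^y_d$. This
cover is closed in a flag bundle over one of the stacks just treated. So
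$Q_d^y$ is proper.
\end{proof}

Let $J_L$ be the tensor product of the Jacobian of $X$ with the
cocharacter lattice of $L/[L,L]$. A bundle defines a point of $J_L$, after
its degree is corrected by a multiple of $x$. Fix a character $\omega$ of
$J_L(\FF_q)$, possibly trivial. Over $\FF_{q^m}$ we compose it with the
norm. Let $\Lc_\omega$ denote the associated local system, pulled back to
any of our stacks. Finally put
$$
U^y_d=Q^y_d\times_{[\bar V_y/\bar L_y]}\{e_y\},
$$
a stack with an action of $\Gamma_y$.

\begin{prop}\label{prop:global}
All weights of $H_c^*(U_d^y,\Lc_\omega)$ are $\geqslant\dim U_d^y-r$.
\end{prop}
\begin{proof}
Put $k=\dim U_d^y$. By Proposition \ref{prop:weights} and Poincar\'e
duality, it suffices to prove that $H^i(U^y_d,\Lc_\omega^{-1})=0$ for
$i>k$. The divisor of $\mathcal T$ defines a map $Q^y_d\to\Sym^kX$. This
divisor avoids $x$ exactly when $\ev$ lands in the open orbit. So we
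obtain a proper map $\pi$ from $U^y_d$ to the affine variety
$\Sym^k(X\setminus x)$.

Consider a point above $k_1x_1+\dots+k_sx_s$, with distinct $x_j$. It is
determined by a $\Gamma$-torsor on $X\setminus\{x,x_1,\dots,x_s\}$, an
extension at $x$, and a point of a variety $S_{d_j}(v_j)$ at each $x_j$.
There are finitely many such torsors, since $p\nmid N$. There are finitely
many extensions at $x$, by the proof of Lemma \ref{lem:orbits}. So by
Proposition \ref{prop:local}(d) the fiber has dimension at most $(k-s)/2$.
Hence $R^j\pi_*\Lc_\omega^{-1}$ is supported in dimension at most $k-j$,
and Artin's vanishing theorem applies.
\end{proof}

\subsection{The Euler characteristic.}
Let $\widetilde\Gamma=\pi_1(O(\CC),e)$. It is a central extension of
$\Gamma$ by $\Pi$, graded by the winding number of $\Delta$. Consider
pairs $(E,\theta)$ on a complex disc, with $\theta$ in $O$ away from the
center, and with a framing at a boundary point which takes $\theta$ to
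$e$. Extend the framing to a trivialization on the disc. The boundary
circle then gives an element $\sigma\in\widetilde\Gamma$. The pairs with
given $\sigma$ form a variety $S_\sigma$, isomorphic to a complex
$S_d(v)$, and $\Gamma$ acts on $\coprod S_\sigma$ by changing the framing.
For $a\in\Gamma$ put
$$
f_a=\sum_\sigma\chi(S_\sigma^a)\,\sigma,\qquad
c_a=\sum_{b,b'\in Z_\Gamma(a)}[\tilde b,\tilde b'],
$$
where tildes denote lifts. These are commuting elements of the completed
group algebra of $\widetilde\Gamma$. They do not depend on $X$, and $f_a$
has constant term $1$.

\begin{prop}\label{prop:euler}
(a) The number $\sum_i(-1)^i\dim H^i(Q_d,\Lc_\omega)$ is the coefficient
of $d$ in
$$
\frac1{|\Gamma|}\sum_{a\in\Gamma}c_a^{\,g}f_a^{\,2-2g}.
$$

(b) We have $\sum_{n(d)=k}\dim H^*(Q_d,\Lc_\omega)\leqslant A_1^{k+g+1}$,
where $A_1$ depends only on $G$.
\end{prop}
\begin{proof}
Lift $X$ and $\Lc_\omega$ to the Witt vectors. The proof of Proposition
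\ref{prop:proper} applies over this base, so we may work over $\CC$.
Topologically, the fiber of $Q_d\to\Sym^kX$ over $\sum k_jx_j$ is the
quotient by $\Gamma$ of
$$
M=\coprod S_{\sigma_1}\times\dots\times S_{\sigma_s}.
$$
The union is over all $b_1,b_1',\dots,b_g,b_g'\in\Gamma$ and all
$\sigma_j$ of degree $k_j$ such that
$\prod[\tilde b_i,\tilde b'_i]\prod\sigma_j=d$. The fibers are locally
constant when the $x_j$ move without colliding.

The local system $\Lc_\omega$ descends to the coarse space, so it does not
affect the Euler characteristic. We have
$\chi(M/\Gamma)=|\Gamma|^{-1}\sum_a\chi(M^a)$. Integration over the
configuration spaces of $X$ turns the term of $a$ into
$c_a^{\,g}\sum_s\binom{2-2g}s(f_a-1)^s$. This is (a).

By \cite{GKM}, the pieces counted in \eqref{eq:paving} are iterated affine
bundles over the varieties $\Hess_\mu$. If $\Hess_\mu$ is nonempty, Lemma
\ref{lem:positive} shows that $n$ is positive on the rays of the cone of
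$\mu$. So the number of nonempty pieces of degree $k_j$ grows
polynomially, and $\dim H^*(M)$ is at most exponential in $k+g$. Finally,
decompose $X(\CC)$ into a point, $2g$ intervals and a disc. The
Fox--Neuwirth cells then give a cell decomposition of $\Sym^kX$ which
refines the multiplicity strata, and whose number of cells is at most
exponential in $k+g$. This proves (b).
\end{proof}

\section{The theta series picture.}

\subsection{The zeta function.}
Write $[H]\in\CC[\Wc]$ for the formal sum of the Frobenius eigenvalues on
a space $H$. Put
$$
Z_\omega=\sum_{d\in\Pi}t^{-n(d)}z^d\sum_i(-1)^i\,[H^i(Q_d,\Lc_\omega)].
$$
By Proposition \ref{prop:proper}, $H^i$ is pure of weight $i$. So
$Z_\omega$ determines the eigenvalues in each degree. At $m=1$ and
$z^d=q^{(1/2-s)n(d)}$ it becomes the Shintani zeta function
$$
\sum_{(E,\theta)}\frac{\omega(E)}{|\Aut(E,\theta)|}\,q^{-s\deg V_E}.
$$
The critical line $\operatorname{Re}s=1/2$ corresponds to unitary $z$.

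\subsection{Constant terms.}
If we drop the condition that $\theta$ be generic, we get the divergent
integral of the theta series,
\begin{equation}\label{eq:theta}
\sum_E\omega(E)\,\frac{|H^0(X,V_E)|}{|\Aut E|}\,t^{-\deg V_E}z^{\deg E}.
\end{equation}
We cut it according to the Harder--Narasimhan type $\mu(E)$, a dominant
element of $\Lambda_\QQ$ \cite{Beh}. Fix an integer $\tau$ which is a
large multiple of $g+1$, the multiplier depending only on $G$. For each
$\alpha\in R_0\cup R_1$ impose one of the conditions
$$
\alpha(\mu)>\tau,\qquad|\alpha(\mu)|\leqslant\tau,\qquad\alpha(\mu)<-\tau.
$$
This cuts the dominant chamber into finitely many cells. The recession
cone of each cell is the closure of a dominant cone $C$. Let $\Omega_C$ be
the union of the cells with given $C$. The centralizer of $C$ in $G$ is a
Levi subgroup, proper when $C\neq0$. Denote its graded pair by
$(L^C,V^C)$.

\begin{prop}\label{prop:constant}
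The part of \eqref{eq:theta} with $\mu(E)\in\Omega_C$ is equal to
\begin{equation}\label{eq:constant}
\sum_{E'}\omega(E')\,
q^{\chi(V^{C>0}_{E'})-\chi(\lf^{C>0}_{E'})}\,
\frac{|H^0(X,V^C_{E'})|}{|\Aut E'|}\,t^{-\deg V_{E'}}z^{\deg E'},
\end{equation}
where $E'$ runs over the $L^C$-bundles with type in $\Omega_C$. This sum
converges in $\Bc((t))$ to the expansion $\widehat\Theta_C$ of an element
$\Theta_C\in\Ac$. The product
$$
\Theta_C\cdot\prod_{\nu\ \text{\rm ray of }C}(1-t^{\delta(\nu)}z^\nu)
$$
is a Laurent polynomial in $z$, supported in $|n(d)|=O(g+1)$.
\end{prop}
\begin{proof}
Let $\mu(E)\in\Omega_C$. The roots of $R_0\cup R_1$ that are positive on
$C$ exceed $\tau$ on $\mu(E)$. So the canonical reduction of $E$ induces a
reduction to the parabolic subgroup of $C$. Let $E'$ be its Levi quotient.
Apply \eqref{eq:harder} to the semistable Levi bundle of $E$. It shows
that, geometrically, $E'$ has a Borel reduction of degree $\mu(E)+O(g)$.
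By the choice of $\tau$ we get
$$
H^1(\lf_{E'}^{C>0})=H^1(V_{E'}^{C>0})=H^0(V_{E'}^{C<0})=0.
$$
Hence $E$ is induced from $E'$, the map $E\mapsto E'$ is a bijection, and
$|\Aut E|=|\Aut E'|\,q^{\chi(\lf_{E'}^{C>0})}$. This gives
\eqref{eq:constant}.

The terms of given type and degree count points on a stack of finite type.
A ray $\nu$ of $C$ is central in $L^C$ and acts trivially on $V^C$. So
twisting $E'$ by $\nu(\Oc_X(x))$ multiplies the summand by
$t^{\delta(\nu)}z^\nu$, and the sum converges by Proposition
\ref{prop:delta}. Now multiply the sum over one cell by the product in the
statement. If $\mu$ is near the cell and $|\mu|$ exceeds a large multiple
of $\tau$, then all walls of the cell near $\mu$ are parallel to one and
the same ray of $C$. The corresponding factor cancels the terms of type
$\mu$. Only types of size $O(\tau)$ remain.
\end{proof}

We call $\Theta_C$ the \emph{constant term} along $C$, and we put
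$\Theta=\sum_C\Theta_C\in\Ac$.

\subsection{The main theorem.}

\begin{thm}\label{thm:main}
For every distinguished pair, every curve $X$ as in Section 2 and every
character $\omega$, we have
$$
Z_\omega=\Theta^+,\qquad\widehat\Theta\in\Bc[[t]].
$$
\end{thm}

The essential point is the second assertion: all terms of negative weight
in \eqref{eq:theta} cancel. The theorem is proved in Section 4. We first
draw its consequences.

\begin{cor}[Lefschetz theorem]\label{cor:lef}
For $i<n(d)$, the element $(-1)^i[H^i(Q_d,\Lc_\omega)]$ is the part of
weight $i$ in the coefficient of $z^d$ in
$$
t^{n(d)}\sum_{C\neq0}\bigl(\Theta_C^+-\widehat\Theta_C\bigr).
$$
Together with Poincar\'e duality and Proposition \ref{prop:euler}(a), this
expresses all Betti numbers of $Q_d$ through proper Levi subgroups of $G$.
\end{cor}
\begin{proof}
The term $\Theta_0$ is a Laurent polynomial in $z$, so its two expansions
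agree. Hence the sum equals $Z_\omega-\widehat\Theta$. By the theorem,
$t^{n(d)}\widehat\Theta$ has weights $\geqslant n(d)$.
\end{proof}

\begin{cor}\label{cor:generic}
Suppose that $\omega\circ\nu$ is a nontrivial character of
$\operatorname{Pic}^0(X)$ for every ray $\nu$ with $n(\nu)<0$. Then
$H^i(Q_d,\Lc_\omega)=0$ for all $d$ and all $i\neq n(d)$. The dimension of
the remaining group is given by Proposition \ref{prop:euler}(a).
\end{cor}
\begin{proof}
Suppose that $C$ has a ray $\nu$ with $n(\nu)<0$. Twisting $E'$ in
\eqref{eq:constant} by the images under $\nu$ of line bundles of degree
zero shows that $\Theta_C=0$. If $C$ has no such ray, then
$\Theta_C^+=\widehat\Theta_C$. So $H^i=0$ for $i<n(d)$. Apply the same to
$\omega^{-1}$ and use duality.
\end{proof}

\begin{cor}[Lindel\"of bound]
There is a constant $A$, depending only on $G$, such that the rational
function $Z_\omega$ satisfies $|Z_\omega(z)|\leqslant A^{g+1}$ at $m=1$,
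for every unitary character $z$ of $\Pi$.
\end{cor}
\begin{proof}
Let $D$ be the product of $1-t^{\delta(\nu)}z^\nu$ over all dominant rays,
and put $P=DZ_{\omega^{-1}}$. By Proposition \ref{prop:constant} and the
theorem, $P$ lies in $\Bc[t]$ and is supported in $|n(d)|=O(g+1)$. By
Proposition \ref{prop:euler}(b), the sum of the absolute values of its
coefficients is at most $A_2^{g+1}$. Let $\iota$ be the automorphism that
inverts the elements of $\Wc$ and fixes $z$. Poincar\'e duality gives
$Z_\omega=\iota(P)/\iota(D)$. Every monomial of $\iota(P)$ has absolute
value $\leqslant1$, and every factor of $\iota(D)$ has absolute value
$\geqslant1-q^{-1/2}$.
\end{proof}

\subsection{Example: covers of degree $3$, $4$ and $5$.}
For the orbits $G_2(a_1)$, $F_4(a_3)$ and $E_8(a_7)$ we have, respectively,
$$
V=S^3\bb2,\quad\bb2\otimes S^2\bb3,\quad\bb4\otimes\wedge^2\bb5,
\qquad\Gamma=S_3,\ S_4,\ S_5.
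$$
These are the spaces that parametrize cubic, quartic and quintic
extensions \cite{WY}. The stacks $Q_d$ are the compactified Hurwitz spaces
of \cite{Deo,Ch}, and $n(d)$ is the number of branch points.

In the cubic case $L=GL_2$ and $V=S^3\bb2\otimes\det^{-1}$. The dominant
rays with $n<0$ are $(0,-1)$, $(-1,-1)$ and $(-1,-2)$. So Corollary
\ref{cor:generic} applies as soon as $\omega^2\neq1$ and $\omega^3\neq1$.
Consider an \'etale cubic $K$-algebra with residue degrees $f_i$ and
discriminant of valuation $j$. By \cite{DW}, the series that counts its
orders by the valuation of the discriminant is
$$
\frac{u^j\prod_i(1+u^{2f_i})}{(1-u^4)(1-qu^6)}.
$$
Setting $q=1$ gives the numbers $\chi(S^a_\sigma)$. Decomposing
Proposition \ref{prop:euler}(a) into characters of the centralizers, we
find for such $\omega$
$$
\sum_d\dim H^{2d}(Q_d,\Lc_\omega)\,u^{2d}=\sum_hh(u)^{2g-2}.
$$
Here $h$ runs over the eight polynomials
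$$
6(1\pm u)^2(1\pm u+u^2),\quad2(1\pm u)(1\pm u^3),\quad
3(1-u^2)^2,\quad3(1+u^2+u^4),
$$
where the signs within a product agree and the last two are taken twice.

\section{The $p$-adic theta integral and the proof of Theorem
\ref{thm:main}.}

\subsection{Convergence.}
Let $F=\FF_q(X)$, with ring of adeles $\mathbb A$. As $L$ is split, all
$L$-bundles on $X$ are generically trivial, so they are described by
adelic double cosets. The maps $\kappa$ and $|\det|$ and the character
$\omega$ are defined on $L(\mathbb A)/L(F)$. By our normalization, $\omega$
is trivial on $L(K)$. Give the integral adelic points of $L$ volume $1$.

Let $\Sc$ be the space of locally constant, compactly supported functions
$V(K)\to\overline\QQ$, and fix an embedding $\overline\QQ\subset\CC_p$. For
$\Phi\in\Sc$ and $h\in L(\mathbb A)$, let $\vartheta_\Phi(h)$ be the sum
of $\Phi(h_x\theta)$ over all $\theta\in V(F)$ such that $h\theta$ is
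integral away from $x$. Put
\begin{equation}\label{eq:padic}
J(\Phi)=\int_{L(\mathbb A)/L(F)}
\vartheta_\Phi(h)\,\omega(h)\,|\det h|^{1/2}z^{\kappa(h)}\,dh.
\end{equation}
The integral means the sum over the orbits of a small compact open
subgroup, each weighted by its volume.

\begin{lemma}\label{lem:padic}
Each coefficient of \eqref{eq:padic} converges in $\CC_p$.
\end{lemma}
\begin{proof}
Fix $d$, and consider an orbit above a bundle $E$ of degree $d$. Its
volume is a constant divided by the order of a subgroup of $\Aut E$. A
Sylow $p$-subgroup of $\Aut E$ consists of unipotent automorphisms. As $p$
is large, the logarithm maps it injectively into $H^0(\lf_E)$. So the
$p$-part of $|\Aut E|$ is at most $q^{h^0(\lf_E)}$.

On the other hand, $\Phi$ is invariant under translation by some
$\varpi^jV(\Oc)$. So $\vartheta_\Phi$ is $|H^0(V_E(-jx))|$ times a sum of
values of $\Phi$. It thus suffices to show that $h^0(V_E)-h^0(\lf_E)$
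tends to infinity as $E$ varies.

Take $\mu$ as in \eqref{eq:harder}, and a dominant $\mu'$ at bounded
distance from it. The subspace $V^{\mu'\geqslant0}$ is stable under the
Borel subgroup, so it defines a subbundle of $V_E$. Riemann--Roch for this
subbundle, and the filtration of $\lf_E$ by line bundles, give
$$
h^0(V_E)\geqslant\sum_{\alpha\in R_1}\max(\alpha(\mu),0)-O(1),\qquad
h^0(\lf_E)\leqslant\sum_{\alpha\in R_0}\max(\alpha(\mu),0)+O(1).
$$
The difference is at least $\frac12(\delta(\mu)+n(d))-O(1)$. We conclude
by Proposition \ref{prop:delta}.
\end{proof}

A convergent $p$-adic series can be rearranged at will. So $J(\Phi)$ does
not depend on the compact open subgroup, and the integral is invariant
under translation. For $h\in L(K)$ put $\Phi^h(v)=|\det h|^{1/2}\Phi(hv)$.
We obtain
\begin{equation}\label{eq:equiv}
J(\Phi^h)=z^{-\kappa(h)}J(\Phi).
\end{equation}
Let $J^\circ$ be defined like $J$, with $\theta$ restricted to $O(F)$. Its
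coefficients are finite sums, by the proof of Proposition
\ref{prop:proper}. The functionals $J^\circ$ and $I(\,\cdot\,,v)$ also
satisfy \eqref{eq:equiv}.

\subsection{Reduction to the open orbit.}
Let $\psi_\gamma$ be the characteristic function of $v_\gamma+V_{y+}$,
divided by $\operatorname{vol}(L_{y+})\,|\Delta(v_\gamma)|^{1/2}$.

\begin{lemma}\label{lem:bernstein}
There is a product of binomials $D$, unchanged by extension of $\FF_q$,
with the following property. The $DI_\gamma$ are Laurent polynomials in
$z$, and every linear map $J'$ from $\Sc$ to formal series in $z$ which
satisfies \eqref{eq:equiv} obeys
$$
D\,J'(\Phi_0)=\sum_\gamma w_\gamma\,(DI_\gamma)\,J'(\psi_\gamma).
$$
\end{lemma}
\begin{proof}
For an $L(K)$-space $S$, let $M(S)$ be the quotient of
$C_c^\infty(S)\otimes\overline\QQ[\Pi]$ by the relations
$\Phi^h=z^{-\kappa(h)}\Phi$. Passing to this quotient is right exact.

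Let $u\in V(K)$ lie outside $O$, and take $\lambda\ne0$ as in
\eqref{eq:JM}. Integration over $L_u(K)$ gives a surjection
$M(L(K))\to M(L(K)u)$. The source is free of rank one, and right
translation by $\lambda(\varpi)$ acts on it by $t^{n(\lambda)}z^{-\lambda}$.
This translation multiplies the integral over $L_u(K)$ by the modulus
$t^{-2\tr(\lambda|\lf_u)}$. In the exact sequence
$$
0\to\lf_u\to\lf\to V\to V/[\lf,u]\to0
$$
the first term has weights $\geqslant0$ and the last has weights $<0$.
Taking the sum of the weights and the sum of their absolute values, we get
$$
n(\lambda)+2\tr(\lambda|\lf_u)=-\delta(\lambda).
$$
Hence $M(L(K)u)$ is killed by $1-t^{\delta(\lambda)}z^\lambda$. This is a
binomial by Proposition \ref{prop:delta}, and it depends only on the
geometric orbit of $u$.

Let $D$ be the product of these binomials over the geometric orbits other
than $O$. Since stabilizers are smooth, the rational orbits inside one
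geometric orbit are open in it. Filtering $V(K)$ by geometric orbits, we
see that $D\Phi_0$ is equivalent to some $\Phi'$ supported in $O(K)$. In
particular $I(\Phi',v_\gamma)=DI_\gamma$.

It remains to decompose $\Phi'$. For $v\in O(K)$ the module $M(L(K)v)$ is
the quotient of $\overline\QQ[\Pi]$ by the relations $z^{\kappa(h)}=1$,
$h\in L_v(K)$. By \eqref{eq:hensel} we have
$$
I(\psi_\gamma,v_\gamma)=\sum_{h\in L_{v_\gamma}(K)}z^{\kappa(h)}.
$$
So $I(\,\cdot\,,v_\gamma)$ is injective on $M(L(K)v_\gamma)$, and the
component of $\Phi'$ in this module is
$I(\Phi',v_\gamma)\psi_\gamma/|L_{v_\gamma}(K)|$. Apply $J'$, and sum over
the orbits by means of Lemma \ref{lem:orbits}.
\end{proof}

\subsection{End of the proof.}
As $\psi_\gamma$ is supported in $O(K)$, we have
$J(\psi_\gamma)=J^\circ(\psi_\gamma)$. Denote this series by $Y_\gamma$.
Unfolding \eqref{eq:padic}, we see that it counts the points of $Q_d^y$
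together with a trivialization of the $\bar L_y$-torsor at $x$ which takes
$\theta$ to $\bar v_\gamma$. These are the points of the twist of $U_d^y$
by $c$. Each is counted with the factor
$$
\omega(E)\,t^{-n(d)+n(y)}z^d=\omega(E)\,t^{-\dim U^y_d}z^d.
$$
The element $c$ has finite order and commutes with Frobenius. So, as $m$
varies, the trace formula and Proposition \ref{prop:global} show that
\begin{equation}\label{eq:Y}
\text{every coefficient of }Y_\gamma\text{ lies in }t^{-r}\,\CC[\Wc_0][t].
\end{equation}

Multiply $D$ by further binomials, so that it clears the denominators of
the $\Theta_C$ and of the $I_\gamma$ in $\Ac$, and contains the products
in Proposition \ref{prop:constant}. Over each $\FF_{q^m}$, the series
$J^\circ(\Phi_0)$ is the value of $Z_\omega$, and $J(\Phi_0)$ is the
$p$-adic sum of \eqref{eq:theta}. The cancellation in the proof of
Proposition \ref{prop:constant} is termwise. Therefore $DJ(\Phi_0)$ is the
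value of $D\Theta$. Apply Lemma \ref{lem:bernstein} to $J$ and to
$J^\circ$, for all $m$. We obtain
$$
D\Theta=\sum_\gamma w_\gamma\,(DI_\gamma)\,Y_\gamma=DZ_\omega,
$$
an identity of formal series in $z$ with coefficients in $\CC[\Wc]$.

The series $Z_\omega$ is supported in $n(d)\geqslant0$, with finitely many
terms for each value of $n(d)$. Dividing the outer equality by $D$ in the
expansion by increasing $n$ gives $Z_\omega=\Theta^+$.

By \eqref{eq:Y}, each $Y_\gamma$ is a Laurent series in $t$ whose
coefficients are formal series in $z$. Such series form a module over
$\Bc((t))$, and $D$ is a unit of $\Bc((t))$. So the first equality gives
$$
\widehat\Theta=\sum_\gamma w_\gamma\,\widehat I_\gamma\,Y_\gamma.
$$
Here $\widehat I_\gamma$ is divisible by $t^r$, by Proposition
\ref{prop:local}(c), and $Y_\gamma$ has a pole of order at most $r$. Hence
$\widehat\Theta\in\Bc[[t]]$. Theorem \ref{thm:main} is proved. \qed

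\end{document}
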